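\documentclass[12pt]{article}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\def\RR{\mathbb R}\def\BB{\mathbb B}\def\Sp{\mathbb S}
\def\eps{\varepsilon}
\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cH{\mathcal H}\def\cJ{\mathcal J}
\def\cN{\mathcal N}\def\cV{\mathcal V}\def\cZ{\mathcal Z}
\def\loc{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Global minimality of the 't Hooft--Polyakov monopole for large and for small Higgs coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $SU(2)$ Yang--Mills--Higgs energy on $\RR^3$, the gauged form of the three-dimensional Ginzburg--Landau energy. For all sufficiently large and all sufficiently small values of the Higgs coupling $\lambda>0$, we prove that the spherically symmetric 't Hooft--Polyakov monopole is, up to symmetries, the only minimizer among fields of nonzero magnetic charge.
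\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ever since 't Hooft \cite{tH} and Polyakov \cite{Po} found their spherically symmetric monopole, it has been expected to have the least energy among all magnetically charged fields. This is classical when the Higgs potential is absent, because minimizers then solve the first-order equations of Bogomolny \cite{Bo}. Here we prove it in the presence of the potential, provided that its coupling constant is large or small. A compact interval of couplings is left open.

Identify $\mathfrak{su}(2)$ with $(\RR^3,\times)$. A configuration is a pair $c=(A,\Phi)$ with $A=A_i\,dx^i$ and $A_i,\Phi\in H^1_\loc(\RR^3,\RR^3)$. We write
\[
D_i=\partial_i+A_i\times,\qquad F_{ij}=\partial_iA_j-\partial_jA_i+A_i\times A_j,\qquad B_k=\tfrac12\epsilon_{ijk}F_{ij}.
\]
For $\lambda>0$, the energy and the magnetic charge are
\[
\cE_\lambda(c)=\int_{\RR^3}\Big[\frac12|B|^2+\frac12|D\Phi|^2+\frac\lambda4(1-|\Phi|^2)^2\Big]dx,\qquad
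N(c)=-\frac1{4\pi}\int_{\RR^3}B_i\cdot D_i\Phi\,dx,
\]
and the admissible class is
\[
\cA_\lambda=\{c:\ \cE_\lambda(c)<\infty,\ N(c)\ne0\}.
\]
This class and the energy are invariant under translations, under gauge transformations in $H^2_\loc(\RR^3,SO(3))$, and under $\Phi\mapsto-\Phi$. Configurations related by these operations are called \emph{equivalent}. With $r=|x|$ and $\omega=x/r$, the fields
\begin{equation}\label{Eq:Ansatz}
\Phi=h(r)\,\omega,\qquad A_i=\frac{1-K(r)}r\,e_i\times\omega
\end{equation}
have energy $4\pi I_\lambda(K,h)$, where
\[
I_\lambda(K,h)=\int_0^\infty\Big[(K')^2+\frac{(1-K^2)^2}{2r^2}+K^2h^2+\frac{r^2}2(h')^2+\frac\lambda4r^2(1-h^2)^2\Big]dr.
\]
The functional $I_\lambda$ has exactly one nonnegative minimizer (see \cite{TFS} and Lemma \ref{Lem:Profile}). The corresponding configuration $c_\lambda$ is the 't Hooft--Polyakov monopole. It has charge one.

\begin{theorem}\label{Thm:Main}
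There exist $0<\lambda_0\le\lambda_1<\infty$ such that, for every $\lambda\in(0,\lambda_0)\cup(\lambda_1,\infty)$, the monopole $c_\lambda$ minimizes $\cE_\lambda$ in $\cA_\lambda$, and every minimizer is equivalent to $c_\lambda$.
\end{theorem}

The competitors are not assumed to be symmetric or close to $c_\lambda$. The constants $\lambda_0,\lambda_1$ are obtained by compactness and are not explicit.

We place the result in context. When $A=0$ and $\lambda=\eps^{-2}$, the energy is that of Ginzburg and Landau and \eqref{Eq:Ansatz} is the degree-one vortex. Its minimality in $\RR^3$ is due to Millot and Pisante \cite{MP}, who extended the planar argument of Mironescu \cite{Mi96}. Its minimality in a ball was recently proved for all $\eps$ and in all dimensions by Ignat and Nguyen \cite{IN}, after \cite{INSZ} in dimensions at least seven and \cite{CLWY} in dimension two. Our starting point was to ask for the gauged counterpart of \cite{IN}. On the gauge-theoretic side, the solution at $\lambda=0$ is explicit \cite{PS}, and its uniqueness follows from the work of Hitchin \cite{Hi} and Donaldson \cite{Do}. For $\lambda>0$, the stability of $c_\lambda$ was studied in \cite{AD,Baa} and its profile in \cite{FOR}. We know of no earlier proof of global minimality for any $0<\lambda<\infty$.

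General references on monopoles are \cite{AH,JT}. Their role in codimension-three concentration is studied in \cite{Bad,PPS}.

We now describe the proof. The arguments of \cite{IN,MP,Mi96} divide the unknown map by a radial profile, and we have no such quotient for a connection. Instead we count Jacobi fields. The gauge-fixed Hessian of a minimizer always has four null directions: three translations and one gauge rotation at infinity. If there are no others, then each infinitesimal rotation acts on gauge-invariant quantities as a translation, and this forces the minimizer to be $c_\lambda$. It therefore suffices to bound the nullity by four.

The main difficulty is the limit $\lambda\to\infty$, which involves several scales. At scale $\lambda^{-1/2}$ the gauge field disappears and a minimizer looks like the Ginzburg--Landau vortex. This core carries at most three null directions. At scale one we obtain a problem with the constraint $|\Phi|=1$, in which $\Phi$ could a priori have many singular points. We identify this limit by combining a weighted form of Bogomolny's inequality with the growing balls of Jerrard \cite{Je} and Sandier \cite{Sa}. A scaling inequality shows that nothing is lost when balls merge, so the bound is sharp. The limit carries at most one null direction. Between the two scales a minimizer looks like $x/|x|$, and Hardy's inequality leaves no room for a null direction there. Deriving uniqueness from a linear analysis across scales is in the spirit of Pacard and Rivi\`ere \cite{PR}.

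Section \ref{Sec2} reduces Theorem \ref{Thm:Main} to the nullity bound. Section \ref{Sec3} treats the limiting problems and their linearizations. The nullity bound is proved in Section \ref{Sec4}, and the appendix contains what we need about the radial profiles.

\section{Reduction to a nullity bound}\label{Sec2}

In this section we construct minimizers, define their null spaces, and show that a minimizer of nullity at most four is the monopole.

Balls and spheres are denoted by $\BB_r(x)$ and $\Sp_r$, and $\cE_\lambda(c;\Omega)$ is the energy in $\Omega$. The Euler--Lagrange equations are
\begin{equation}\label{Eq:EL}
-D_iD_i\Phi=\mu\Phi,\qquad D_jF_{ji}=\Phi\times D_i\Phi,\qquad\text{where }\mu=\lambda(1-|\Phi|^2).
\end{equation}
Their weak solutions are smooth in a suitable gauge \cite[Chapter V]{JT}. We use Uhlenbeck's theorems \cite{Uh,We} in the following form. If $\|B\|_{L^2}\le C_0$, then every ball of radius $r_0(C_0)$ has a gauge in which $\dv A=0$ and $\|A\|_{H^1}\le C(C_0)$. For a sequence with $\|B\|_{L^2}\le C_0$, these gauges can be patched along a subsequence so that $A$ is bounded in $H^1_\loc(\RR^3)$, and in $H^2_\loc(\RR^3)$ if the local potentials are bounded in $H^2$. By Kato's inequality, the Sobolev and Hardy inequalities hold with $D$ in place of $\nabla$.

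Where $\Phi\neq0$, set $n=\Phi/|\Phi|$ and
\[
\beta_k=-n\cdot B_k,\qquad B_k^\perp=B_k+\beta_kn,\qquad j_k=\tfrac12\epsilon_{kil}\,n\cdot(D_in\times D_ln).
\]
The field $\beta+j$ differs from the pull-back of the area form of $\Sp^2$ by $-\curl(n\cdot A)$. Together with the Bianchi identity $D_iB_i=0$, this gives, for closed surfaces $\Sigma$,
\begin{equation}\label{Eq:Flux}
\int_\Sigma(\beta+j)\cdot\nu=4\pi\deg(n,\Sigma),\qquad \dv\beta=-B_k^\perp\cdot D_kn,\qquad |j|\le\tfrac12|Dn|^2.
\end{equation}
For the fields \eqref{Eq:Ansatz} with $K,h>0$, we have
\begin{equation}\label{Eq:Sym}
Dn=K\,d\omega,\quad \beta=b\,\omega,\quad B^\perp=-G\,Dn,\qquad\text{where } b=\frac{1-K^2}{r^2},\quad G=-\frac{K'}K.
\end{equation}

\begin{lemma}\label{Lem:Comp}
Let $\lambda_k>0$ converge to $\lambda\in[0,\infty)$. Let $c_k\in\cA_{\lambda_k}$ have bounded energies and satisfy the first equation in \eqref{Eq:EL}. Then $|\Phi_k|\le1$ and the functions $|\Phi_k|$ are uniformly H\"older continuous on $\RR^3$. After translations, gauge transformations and extraction of a subsequence, $A_k\rightharpoonup A$ in $H^1_\loc$ and $\Phi_k\rightharpoonup\Phi$ in $H^2_\loc$, where
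\[
1-|\Phi|\in L^6,\qquad N(c)\in\mathbb Z\setminus\{0\},\qquad \cE_\lambda(c)\le\liminf\cE_{\lambda_k}(c_k).
\]
\end{lemma}

\begin{proof}
The function $(|\Phi_k|-1)_+$ is subharmonic and in $L^2$, so it vanishes. In Uhlenbeck's gauges, the equation bounds $\Phi_k$ locally in $W^{2,3/2}$, and then in $H^2\subset C^{0,1/2}$. Since $\|1-|\Phi_k|\|_{L^6}\le C\|D\Phi_k\|_{L^2}$, a bounded number of unit balls cover $\{|\Phi_k|\le\frac12\}$.

Consider any configuration with $B,D\Phi\in L^2$, $\Phi\in H^2_\loc$, $1-|\Phi|\in L^6$ and $|\Phi|\ge\frac12$ outside a ball. For almost every large $R$, \eqref{Eq:Flux} gives
\[
-\int_{\BB_R}B_i\cdot D_i\Phi=\int_{\Sp_R}|\Phi|\,\beta\cdot\omega=4\pi\deg(n,\Sp_R)-\int_{\Sp_R}\big(j+(1-|\Phi|)\beta\big)\cdot\omega.
\]
By H\"older's inequality, the mean of the last integral over $R\in(\rho,2\rho)$ tends to zero as $\rho\to\infty$. Hence $N$ is the degree of $n$ at infinity.

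Along a subsequence, the distance between any two covering balls either stays bounded or tends to infinity. This divides the balls into groups. The degrees of $n_k$ around the groups add up to $N(c_k)\ne0$, so some group has nonzero degree. Translate it to the origin and pass to a weak limit. As $\Phi_k\to\Phi$ locally uniformly, $|\Phi|\ge\frac12$ outside a ball and $n$ has nonzero degree at infinity. The energy is lower semicontinuous.
\end{proof}

\begin{lemma}\label{Lem:Exist}
For every $\lambda>0$, $\cE_\lambda$ has a minimizer in $\cA_\lambda$. Every minimizer solves \eqref{Eq:EL}, has bounded $B$ and $D\Phi$, satisfies $|\Phi|\le 1$ and $|\Phi|\to1$ at infinity, and has $\deg(n,\Sp_R)=N\neq0$ for large $R$.
\end{lemma}

\begin{proof}
By the Bianchi identity, $N(A,\Phi+\psi)=N(A,\Phi)$ whenever $\psi\in L^6$ and $D\psi\in L^2$. Given a minimizing sequence, replace each $\Phi_k$ by a minimizer of $\cE_\lambda(A_k,\Phi_k+\psi)$ over such $\psi$. Lemma \ref{Lem:Comp} then produces a minimizer. Compactly supported variations preserve $N$, so minimizers solve \eqref{Eq:EL}. The other assertions follow from local elliptic estimates and the preceding proof.
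\end{proof}

The next lemma recognizes the fields \eqref{Eq:Ansatz} from gauge-invariant data.

\begin{lemma}\label{Lem:Recog}
Let $K,h$ be smooth and positive on $(0,\infty)$, and let $c$ be smooth outside a finite set containing $0$. Suppose that $|\Phi|=h(r)$, $D_\omega n=0$, $B^\perp=-G\,Dn$, and that $X\mapsto(r/K)D_Xn$ is an orientation-preserving isometry of $\omega^\perp$ onto $n^\perp$. Then, outside the finite set, $c$ is a gauge transform of \eqref{Eq:Ansatz}.
\end{lemma}

\begin{proof}
Define $g\in SO(3)$ by $g\omega=n$ and $gX=(r/K)D_Xn$ for $X\perp\omega$. In the gauge given by $g$, we have $n=\omega$ and $D\omega=K\,d\omega$. Thus $A$ differs from the potential in \eqref{Eq:Ansatz} by $\gamma\,\omega$ for a real one-form $\gamma$. The parts of the two curvatures orthogonal to $\omega$ differ by $-K\gamma\wedge d\omega$. They agree by \eqref{Eq:Sym}, and $d\omega$ has rank two, so $\gamma=0$.
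\end{proof}

Let $c$ be a minimizer. For $Z=(a,\phi)\in C_c^\infty$, the second variation is
\[
\begin{split}
Q(Z)=\int\Big[&|\curl_Aa|^2+F_{ij}\cdot(a_i\times a_j)+|D\phi+a\times\Phi|^2\\
&+2D_i\Phi\cdot(a_i\times\phi)+2\lambda(\Phi\cdot\phi)^2-\mu|\phi|^2\Big]dx\ge0.
\end{split}
\]
Infinitesimal gauge transformations are given by $\Gamma\chi=(-D\chi,\chi\times\Phi)$, with adjoint $\Gamma^*Z=D_ia_i+\Phi\times\phi$. We have $Q(Z+\Gamma\chi)=Q(Z)$ for $\chi\in C_c^\infty$. Integration by parts gives
\begin{equation}\label{Eq:H}
\cH(Z):=Q(Z)+\|\Gamma^*Z\|_{L^2}^2=\|Z\|_c^2+\int\cV(Z)\,dx,
\end{equation}
where
\begin{align*}
\|Z\|_c^2&=\int\big[|DZ|^2+|\Phi\times Z|^2+2\lambda(\Phi\cdot\phi)^2\big]dx,\\
\cV(Z)&=2F_{ij}\cdot(a_i\times a_j)+4D_i\Phi\cdot(a_i\times\phi)-\mu|\phi|^2.
\end{align*}
Let $X_c$ be the space of fields $Z\in L^6$ with $\|Z\|_c<\infty$. By Hardy's inequality, smooth fields with compact support in $\RR^3\setminus\{0\}$ are dense in $X_c$.

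Where $|\Phi|\ge\frac12$, the first two terms of $\cV$ are bounded by $C(|B|+|D\Phi|)|Z||\Phi\times Z|$, and $|\phi|^2\le4|\Phi\times\phi|^2+4(\Phi\cdot\phi)^2$. Moreover $\|Z\|_{L^6}+\|\Phi\times Z\|_{L^3}\le C\|Z\|_c$. Hence, if $|\Phi|\ge\frac12$ outside $\BB_R$,
\begin{equation}\label{Eq:Tail}
\int_{|x|>R}|\cV(Z)|\le C\,\tau(c,R)\|Z\|_c^2,\qquad
\tau(c,R)=\cE_\lambda(c;\RR^3\setminus\BB_R)^{1/2}+\sup_{|x|>R}\frac{\mu}{\min(1,\lambda)},
\end{equation}
with an absolute constant $C$. Since $\tau(c,R)\to0$ as $R\to\infty$, the form $\int\cV$ is compact on $X_c$. Therefore the null space
\[
\cN_c=\{Z\in X_c:\ \cH(Z)=0\}
\]
is finite-dimensional, and there is $\kappa>0$ such that
\begin{equation}\label{Eq:Gap}
\cH(Z)\ge\kappa\dist(Z,\cN_c)^2\quad\text{for all }Z\in X_c.
\end{equation}

\begin{lemma}\label{Lem:Inv}
Let $c$ be a minimizer with $\dim\cN_c\le4$. Then, after a translation, the function $|\Phi|^2$ and the tensor $D_i\Phi\cdot D_j\Phi$ are invariant under rotations.
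\end{lemma}

\begin{proof}
Let $\Pi(Z)$ be the first variation of the pair $(|\Phi|^2,D_i\Phi\cdot D_j\Phi)$ in the direction $Z$. The map $\Pi:X_c\to L^2_\loc$ is continuous, and $\Pi\circ\Gamma=0$. Let $\theta_R$ be a cut-off between $\BB_R$ and $\BB_{2R}$ with $|\nabla\theta_R|\le2/R$. If $Z$ is a smooth solution of the linearization of \eqref{Eq:EL}, then testing with $\theta_R^2Z$ gives
\begin{equation}\label{Eq:Cut}
Q(\theta_RZ)\le\int|\nabla\theta_R|^2|Z|^2.
\end{equation}

We first show that $\dim\Pi(\cN_c)\le3$. Note that $\Gamma\Phi=(-D\Phi,0)\in L^2$. Minimize $\|\Gamma\chi\|_{L^2}$ over $\chi-\Phi\in L^6$, and let $\chi_0$ be the minimizer. Then $Z_0=\Gamma\chi_0$ is a smooth $L^2$ solution of the linearized equations, and $\Gamma^*Z_0=0$. By \eqref{Eq:Cut}, $\cH(\theta_RZ_0)\to0$. The coefficients of $\cV$ are bounded, so \eqref{Eq:H} bounds $\|\theta_RZ_0\|_c$. Thus $Z_0\in\cN_c$, and $\Pi(Z_0)=0$. If $Z_0$ were zero, then $\chi_0$ would be a covariantly constant unit field with $\chi_0\times\Phi=0$. Near infinity we would have $n=\pm\chi_0$, which has degree zero. Hence $Z_0\ne0$.

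Now let $\xi$ be a Killing field of $\RR^3$. The field $Z_\xi=(\xi^jF_{ji}\,dx^i,\ \xi^jD_j\Phi)$ equals the Lie derivative of $c$ along $\xi$ plus $\Gamma(\xi^jA_j)$. It therefore solves the linearized equations, and $\Pi(Z_\xi)$ is the Lie derivative of the pair above. By \eqref{Eq:Cut},
\[
Q(\theta_RZ_\xi)\le C\,\cE_\lambda(c;\RR^3\setminus\BB_R)\to0.
\]
The set $\Gamma^*\Gamma(C_c^\infty)$ is dense in $L^2$, since an element of its orthogonal complement has a subharmonic modulus in $L^2$. We can thus choose $\chi_R\in C_c^\infty$ such that $Y_R=\theta_RZ_\xi+\Gamma\chi_R$ satisfies $\|\Gamma^*Y_R\|_{L^2}\to0$. Then $\cH(Y_R)\to0$, and $\dist(Y_R,\cN_c)\to0$ by \eqref{Eq:Gap}. On $\BB_R$ we have $\Pi(Y_R)=\Pi(Z_\xi)$. As $\Pi(\cN_c)$ is finite-dimensional, it follows that $\Pi(Z_\xi)\in\Pi(\cN_c)$.

The Killing fields form a six-dimensional space, so those with $\Pi(Z_\xi)=0$ form a space of dimension at least three. Their flows preserve the zero set of $\Phi$, which is compact and nonempty. They therefore fix the center of the smallest ball containing this set. By dimension, they are all the infinitesimal rotations about that point.
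\end{proof}

\begin{lemma}\label{Lem:Rigid}
A minimizer with $\dim\cN_c\le4$ is equivalent to $c_\lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lem:Inv} we may assume that $|\Phi|=h(r)$. Suppose that $h(r_0)=0$ for some $r_0>0$. Changing the sign of $\Phi$ in $\BB_{r_0}$ gives another minimizer $(A,\tilde\Phi)$. The field $\psi=\Phi+\tilde\Phi$ solves $-D_iD_i\psi=\mu\psi$ and vanishes in $\BB_{r_0}$. Unique continuation then gives $\Phi=0$ outside $\BB_{r_0}$, which is absurd. So $h>0$ on $(0,\infty)$.

The tensor $D_in\cdot D_jn$ is also rotation invariant. Hence there is a locally Lipschitz function $K\ge0$ such that
\[
D_Xn\cdot D_Yn=r^{-2}K(r)^2X\cdot Y,\qquad D_\omega n\cdot D_Xn=0\qquad\text{for }X,Y\perp\omega.
\]
Set $m(r)=\frac1{4\pi}\int_{\Sp_r}\beta\cdot\omega$, so that $m(0+)=0$. If $K\equiv0$, then \eqref{Eq:Flux} gives $m\equiv N\neq0$, which is impossible. Wherever $K(r)>0$, we have $D_\omega n=0$, and $Dn$ is an isomorphism from $T\Sp_r$ onto $n^*T\Sp^2$. Comparing Euler numbers, $N=\pm1$ according as this isomorphism preserves or reverses orientation. After replacing $\Phi$ by $-\Phi$ if necessary, $N=1$. Then $m=1-K^2$ for all $r$, by \eqref{Eq:Flux}.

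We have $4\pi m'=-\int_{\Sp_r}B_k^\perp\cdot D_kn$, and $K'=0$ almost everywhere on $\{K=0\}$. The Cauchy--Schwarz inequality gives, for almost every $r$,
\[
\frac1{4\pi}\int_{\Sp_r}\frac12|\beta|^2\ge\frac{(1-K^2)^2}{2r^2},\qquad \frac1{4\pi}\int_{\Sp_r}\frac12|B^\perp|^2\ge(K')^2.
\]
Consequently $\cE_\lambda(c)\ge4\pi I_\lambda(K,h)\ge\cE_\lambda(c_\lambda)$, and equality holds throughout. Thus $(K,h)$ is the profile of $c_\lambda$, and in particular $K>0$. Equality in the second inequality above means that $B^\perp=-G\,Dn$. Lemma \ref{Lem:Recog} now applies. The gauge transformation it provides is in $H^2_\loc$ across the origin, because it relates two potentials in $H^1_\loc$.
\end{proof}

\begin{proposition}\label{Prop:Key}
If $\lambda>0$ is sufficiently small or sufficiently large, then $\dim\cN_c\le4$ for every minimizer $c$ of $\cE_\lambda$ in $\cA_\lambda$.
\end{proposition}

\begin{proof}
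Combine Propositions \ref{Prop:Small} and \ref{Prop:Large} below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Minimizers exist by Lemma \ref{Lem:Exist}. For $\lambda$ as in Proposition \ref{Prop:Key}, each of them is equivalent to $c_\lambda$ by Lemma \ref{Lem:Rigid}.
\end{proof}

\section{Sharp estimates for the limiting problems}\label{Sec3}

In this section we identify the limit of minimizers at unit scale as $\lambda\to\infty$, and we bound the nullities of the three limiting problems that appear in Section \ref{Sec4}.

\subsection{Estimates for the energy under the constraint $|\Phi|=1$}

Let $\cA_\infty$ be the set of configurations that are smooth outside a finite set, have $\Phi=n$ of unit length, and satisfy
\[
\cE_\infty(c)=\frac12\int\big(|B|^2+|Dn|^2\big)dx<\infty,\qquad N(c)\ne0.
\]
Let $K_\infty$ be a nonnegative minimizer of $I_\lambda(\cdot,1)$, a functional that does not depend on $\lambda$, and let $I_\infty$ be the minimum. Denote by $c_\infty$ the configuration \eqref{Eq:Ansatz} with $(K,h)=(K_\infty,1)$, and by $b_\infty,G_\infty$ the functions in \eqref{Eq:Sym}. By Lemma \ref{Lem:G},
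\begin{equation}\label{Eq:G}
0<G_\infty<1,\qquad G_\infty'>0,\qquad G_\infty(\infty)=1,\qquad b_\infty=1-G_\infty^2+G_\infty'.
\end{equation}

\begin{proposition}\label{Prop:Inf}
Every $c\in\cA_\infty$ satisfies $\cE_\infty(c)\ge4\pi I_\infty$. If equality holds, then $c$ is equivalent to $c_\infty$ outside a finite set.
\end{proposition}

Call $G:(0,\rho]\to[0,1]$ \emph{admissible} if it is nondecreasing and locally Lipschitz. For such $G$, set $\alpha=1-G^2$, $b=\alpha+G'$, and
\[
\cJ_\rho(G)=\int_0^\rho\Big(\alpha-\frac{r^2}2b^2\Big)dr,\qquad
\Lambda(\rho,g)=\sup\{\cJ_\rho(G):\ G\text{ admissible},\ G(\rho)=g\}.
\]
Completing squares with the help of \eqref{Eq:Flux}, we get
\begin{equation}\label{Eq:Cal}
\begin{split}
\tfrac12|B|^2+\tfrac12|Dn|^2={}&\tfrac12|B^\perp+G\,Dn|^2+\tfrac12|\beta-b\,\omega|^2+\alpha\big(\tfrac12|Dn|^2-j\cdot\omega\big)\\
&+\dv(G\beta)+\alpha(\beta+j)\cdot\omega-\tfrac12b^2.
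\end{split}
\end{equation}
For $c=c_\infty$ and $G=G_\infty$, the three terms on the first line of the right side vanish. Integrating, we find
\begin{equation}\label{Eq:Value}
\lim_{\rho\to\infty}\cJ_\rho(G_\infty)=I_\infty-1.
\end{equation}

The following scaling inequality is what allows balls to merge without loss.

\begin{lemma}\label{Lem:Scale}
Let $G$ be admissible on $(0,\rho]$ and let $0<s<\rho$. Then $\Lambda(s,G(\rho))\ge\frac s\rho\cJ_\rho(G)$, with strict inequality when $G=G_\infty$.
\end{lemma}

\begin{proof}
With $t=s/\rho<1$, a change of variables gives
\[
\cJ_s\big(G(\cdot/t)\big)=t\int_0^\rho\Big(\alpha-\frac{r^2}2(t\alpha+G')^2\Big)dr.
\]
Since $\alpha,G'\ge0$, we have $(t\alpha+G')^2\le b^2$, with strict inequality where $\alpha>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Inf}]
Put $m(\Omega)=-\frac1{4\pi}\int_\Omega B_i\cdot D_in$, so that $4\pi|m(\Omega)|\le\cE_\infty(c;\Omega)$. As $\beta\in L^2$, the flux of $\beta$ through spheres around a singular point tends to zero along a sequence of radii. So if the boundary of a ball $\BB$ avoids the singular points and $d(\BB)$ is the degree of $n$ on it, then
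\[
\int_{\partial\BB}\beta\cdot\nu=4\pi m(\BB),\qquad \int_{\partial\BB}j\cdot\nu=4\pi\big(d(\BB)-m(\BB)\big).
\]
Since $j\in L^1$, the degrees of the singular points add up to $N$. We say that a ball $\BB$ of radius $\rho$ is \emph{good} if
\begin{equation}\label{Eq:Good}
\frac1{4\pi}\cE_\infty(c;\BB)-g|m(\BB)|\ge\Lambda(\rho,g)\quad\text{for all }g\in[0,1].
\end{equation}

\emph{Growth.} Consider concentric spheres on which $n$ has nonzero degree, and put $M(r)=|m(\BB_r)|$. For admissible $G$, we have pointwise
\[
\tfrac12|B|^2+\tfrac12|Dn|^2\ge G|\dv\beta|+b|\beta|-\tfrac12b^2+\alpha|j|.
\]
The integrals of $|\dv\beta|$, $|\beta|$ and $|j|$ over $\Sp_r$ are at least $4\pi M'$, $4\pi M$ and $4\pi(1-M)$ respectively. Hence
\begin{equation}\label{Eq:Grow}
\frac{d}{dr}\Big[\frac1{4\pi}\cE_\infty(c;\BB_r)-G(r)M(r)-\cJ_r(G)\Big]\ge0.
\end{equation}
It follows that a good ball remains good when it expands through such spheres. For the same reason, small balls centered at a singular point of nonzero degree are good.

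\emph{Merging.} Let $\BB$ have radius $\rho=\sum\rho_i$ and contain non-overlapping good balls $\BB^i$ of radii $\rho_i$. Using $4\pi|m|\le\cE_\infty$ on $\BB\setminus\bigcup\BB^i$, and then Lemma \ref{Lem:Scale}, we get
\begin{equation}\label{Eq:Merge}
\frac1{4\pi}\cE_\infty(c;\BB)-g|m(\BB)|\ge\sum_i\Lambda(\rho_i,g)\ge\Lambda(\rho,g).
\end{equation}
Thus $\BB$ is good. If there are at least two balls and $g=G_\infty(\rho)$, the middle term is strictly larger than $\cJ_\rho(G_\infty)$.

\emph{Conclusion.} Start from small disjoint balls centered at the singular points of nonzero degree. Expand at unit speed all balls of nonzero degree and keep the others fixed. Whenever two balls meet, replace them by a ball that contains both and whose radius is the sum of their radii; repeat this until the balls are disjoint. All balls remain good, and there are finitely many mergers. As $N\ne0$, some ball is always expanding, so after the last merger a single ball remains and grows indefinitely. By \eqref{Eq:Good}, \eqref{Eq:Grow} with $G=G_\infty$, and \eqref{Eq:Value},
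\[
\frac1{4\pi}\cE_\infty(c)\ge I_\infty-1+|N|\ge I_\infty.
\]
The first inequality is strict if a merger has occurred.

In the case of equality there is therefore just one singular point of nonzero degree, and $|N|=1$. We may assume that this point is $0$ and that $N=1$. Integrating \eqref{Eq:Cal} with $G=G_\infty$, we find that the first three terms on its right side vanish. So $D_\omega n=0$, $Dn$ is conformal and orientation preserving on $\omega^\perp$, $\beta=b_\infty\omega$, and $B^\perp=-G_\infty Dn$. Finally,
\[
G_\infty|Dn|^2=\dv\beta=r^{-2}(r^2b_\infty)'=2r^{-2}G_\infty K_\infty^2.
\]
All the hypotheses of Lemma \ref{Lem:Recog} hold.
\end{proof}

\subsection{Estimates for the linearized equations}

For $c=c_\infty$, define $X_c$, $\cH$ and $\cN_c$ as in Section \ref{Sec2}, but impose $\Phi\cdot\phi=0$ and put $\mu=|D\Phi|^2$. Then $Q$ is the second variation of $\cE_\infty$ under the constraint $|\Phi|=1$. By \eqref{Eq:G}, the coefficients of $\cV$ are $O(r^{-2})$, so $\cH$ is bounded on $X_c$.

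\begin{lemma}\label{Lem:NInf}
We have $\cH\ge0$ on $X_{c_\infty}$, and $\dim\cN_{c_\infty}\le1$.
\end{lemma}

\begin{proof}
We drop the subscript $\infty$ from $K,G$, and write $W=D\omega=K\,d\omega$ and $Jv=\omega\times v$. Let $(e_1,e_2)$ be a positive orthonormal frame of $\omega^\perp$. Every $Z$ can be written as $Z=\Gamma(J\phi)+(\tilde a,0)$. The variation $(\tilde a,0)$ changes $Dn$ by $u=\tilde a\times\omega$. For $Z$ smooth and compactly supported away from $0$, \eqref{Eq:Cal} gives
\[
Q(Z)=\int\Big[|\dot B^\perp+Gu|^2+|\dot\beta|^2+(1-G^2)\big(|u(\omega)|^2+|u(e_2)-Ju(e_1)|^2\big)\Big]dx,
\]
where dots denote first variations in the direction $(\tilde a,0)$. By density $\cH\ge0$. Moreover, if $Z\in\cN_{c_\infty}$, then $\Gamma^*Z=0$ and the four squares vanish. Such a field $Z$ is smooth away from $0$ by elliptic regularity.

The vanishing of the last two squares means that $u=zW+z_1JW$ for real functions $z,z_1$. After subtracting $\Gamma(z_1\omega)$, we have $\tilde a=\gamma\,\omega+zJW$ for a real one-form $\gamma$. Then
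\[
\dot F^\perp=-\gamma\wedge W+dz\wedge JW+zF^\perp,\qquad \omega\cdot\dot F(e_1,e_2)=d\gamma(e_1,e_2)+2r^{-2}K^2z.
\]
The condition $\dot B^\perp=-Gu=zB^\perp$ becomes $\gamma\wedge W=dz\wedge JW$, that is, $\partial_rz=0$ and $\gamma=J\nabla z$. The condition $\dot\beta=0$ then gives $-\Delta_{\Sp^2}z=2K^2z$. Since $0<2K^2<2$, we get $z=0$ and $\gamma=0$.

Thus $Z=\Gamma\chi$ in $\RR^3\setminus\{0\}$, with $\Gamma^*\Gamma\chi=0$. As $D\chi\in L^6$, Morrey's inequality gives $|\chi|\le C(1+r^{1/2})$. The average of $\chi$ under rotations has the form $\bar\eta(r)\omega$, where $(r^2\bar\eta')'=2K^2\bar\eta$. By the maximum principle, the solutions of this equation that are bounded near $0$ form a space of dimension at most one.

Write $\chi-\bar\eta\omega=\eta\omega+\chi^\perp$, where $\eta$ has mean zero on spheres, and let $y(r)$ be the $L^2(\Sp^2)$ norm of this field at radius $r$. The function $y$ is subharmonic. For $r\ge3$,
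\[
\int_{\Sp^2}\big(|\nabla\eta-K\chi^\perp|^2+r^2|\chi^\perp|^2\big)\ge\int_{\Sp^2}\Big(\frac34|\nabla\eta|^2+(r^2-3)|\chi^\perp|^2\Big)\ge\frac32y^2,
\]
and hence $(r^2y')'\ge\frac32y$. The positive root of $p(p+1)=\frac32$ exceeds $\frac12$, while $y=O(r^{1/2})$. By comparison, $y\to0$ at infinity, and so $y\equiv0$.
\end{proof}

Let $U=f(r)\omega$ be the entire vortex solving $-\Delta U=(1-|U|^2)U$ in $\RR^3$. It satisfies $f'>0$ and $0<1-f^2\le Cr^{-2}$; see \cite{MP}. The next lemma uses the Hardy decomposition familiar from \cite{Mi95,IN24}.

\begin{lemma}\label{Lem:NCore}
Let $\phi\in L^6$ satisfy $\nabla\phi\in L^2$, $U\cdot\phi\in L^2$ and $-\Delta\phi+2(U\cdot\phi)U=(1-f^2)\phi$. Then $\phi$ is a linear combination of $\partial_1U,\partial_2U,\partial_3U$.
\end{lemma}

\begin{proof}
The form $q(\phi)=\int\big[|\nabla\phi|^2+2(U\cdot\phi)^2-(1-f^2)|\phi|^2\big]$ vanishes at $\phi$. It splits over normalized spherical harmonics $Y$, with $-\Delta_{\Sp^2}Y=LY$. For
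\[
\phi=\eta(r)Y\omega+L^{-1/2}\big(\zeta(r)\nabla Y+\xi(r)\,\omega\times\nabla Y\big),
\]
where only $\eta$ is present if $L=0$, we have
\begin{equation}\label{Eq:Ang}
\int_{\Sp^2}|\nabla_{\Sp^2}\phi|^2=(L+2)\eta^2+L\zeta^2-4\sqrt L\,\eta\zeta+L\xi^2.
\end{equation}
The identities below hold for compactly supported functions, and they extend as lower bounds for $q$ by density and Fatou's lemma. All integrals are taken with respect to $r^2dr$.

By the equation for $f$, the mode $L=0$ contributes $\int f^2((\eta/f)')^2+2f^2\eta^2$. Each $\xi$ contributes $\int f^2((\xi/f)')^2+(L-2)r^{-2}\xi^2$. For $L=2$, the pair $(z_1,z_2)=(f',\sqrt2f/r)$ is a positive solution of the system for $(\eta,\zeta)$, so this pair contributes
\[
\int z_1^2\Big(\Big(\frac\eta{z_1}\Big)'\Big)^2+z_2^2\Big(\Big(\frac\zeta{z_2}\Big)'\Big)^2+\frac{2\sqrt2}{r^2}z_1z_2\Big(\frac\eta{z_1}-\frac\zeta{z_2}\Big)^2.
\]
For $L>2$ we must add the integral of $r^{-2}\big[(L-2)(\eta^2+\zeta^2)-4(\sqrt L-\sqrt2)\eta\zeta\big]$, which is positive definite. So every contribution is nonnegative and must vanish. As $U\notin L^6$, only multiples of $(z_1,z_2)$ with $L=2$ remain. These are the fields $\partial_iU$.
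\end{proof}

Finally, for $\lambda=0$ we have $\cE_0(c)=4\pi N(c)+\frac12\|B+D\Phi\|_{L^2}^2$. Let $c_0$ be \eqref{Eq:Ansatz} with $K=r/\sinh r$ and $h=\coth r-1/r$. We use two classical facts; see \cite{Hi,Do,Ta}, \cite[Chapters 2 and 3]{AH} and, for the behavior at infinity, \cite[Chapter IV]{JT}.
\begin{enumerate}[(B1)]
\item Every finite-energy solution of $B=-D\Phi$ with $1-|\Phi|\in L^6$ and $N=1$ is equivalent to $c_0$.
\item At $c_0$, the $L^2$ solutions of $\curl_Aa+D\phi+a\times\Phi=0$, $\Gamma^*Z=0$ form a four-dimensional space.
\end{enumerate}

\begin{lemma}\label{Lem:NZero}
We have $\dim\cN_{c_0}\le4$.
\end{lemma}

\begin{proof}
At $c_0$, the form $\cH$ is the sum of the squared $L^2$ norms of the two expressions in (B2). So it suffices to show that $\cN_{c_0}\subset L^2$. The part of $Z\in\cN_{c_0}$ orthogonal to $\omega$ is in $L^2$ by the definition of $X_{c_0}$. For the other part,
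\[
|\curl(\omega\cdot a)+\nabla(\omega\cdot\phi)|+|\dv(\omega\cdot a)|\le C|D\omega||Z|\in L^{6/5},
\]
because $|D\omega|=\sqrt2/\sinh r\in L^{3/2}$. The operator on the left is the flat Dirac operator, and $\omega\cdot Z\in L^6$. The Hardy--Littlewood--Sobolev inequality gives $\omega\cdot Z\in L^2$.
\end{proof}

\section{Compactness and nullity of minimizers}\label{Sec4}

In this section we prove Proposition \ref{Prop:Key}. Throughout, $c_k$ is a minimizer of $\cE_{\lambda_k}$ in $\cA_{\lambda_k}$, and we pass to subsequences without relabeling. Comparison with $c_\infty$ gives $\cE_{\lambda_k}(c_k)\le4\pi I_\infty$. We call the sequence \emph{tight} if $\lim_{R\to\infty}\limsup_k\tau(c_k,R)=0$, with $\tau$ as in \eqref{Eq:Tail}.

\begin{lemma}\label{Lem:Mass}
Suppose that $(c_k)$ is tight. Let $Z_k=(a_k,\phi_k)\in\cN_{c_k}$ satisfy $\|Z_k\|_{c_k}=1$ and $Z_k\to0$ in $L^4_\loc$. Then
\[
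\lim_{R\to\infty}\liminf_k\int_{\BB_R}\mu_k|\phi_k|^2\ge1.
\]
\end{lemma}

\begin{proof}
By \eqref{Eq:H}, $\int\cV(Z_k)=-1$. The exterior of $\BB_R$ is controlled by \eqref{Eq:Tail}. In $\BB_R$, the first two terms of $\cV$ contribute at most $C\|Z_k\|_{L^4(\BB_R)}^2$, which tends to zero.
\end{proof}

\begin{proposition}\label{Prop:Small}
If $\lambda_k\to0$, then $\dim\cN_{c_k}\le4$ for large $k$.
\end{proposition}

\begin{proof}
Let $(K,h)$ be the profile of $c_0$. Testing with $(K,\min\{1,(1+\delta)h\})$ and letting $\delta\to0$ shows that $\limsup\cE_{\lambda_k}(c_k)\le4\pi$. The limit $c$ given by Lemma \ref{Lem:Comp} satisfies $4\pi\le4\pi|N(c)|\le\cE_0(c)\le4\pi$. By (B1), it is equivalent to $c_0$. No energy is lost in the limit, so $\lim_R\limsup_k\cE_{\lambda_k}(c_k;\RR^3\setminus\BB_R)=0$. The Sobolev inequality in $\RR^3\setminus\BB_R$ and the uniform H\"older continuity of $|\Phi_k|$ make $1-|\Phi_k|$ uniformly small there. Hence $(c_k)$ is tight.

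Suppose that $\dim\cN_{c_k}\ge5$. Fix a ball on which restriction is injective on $\cN_c$. By Lemma \ref{Lem:NZero}, we can choose $Z_k\in\cN_{c_k}$ of norm one that is $L^2$-orthogonal to $\cN_c$ on this ball. Then $Z_k\to Z$ weakly in $H^1_\loc$ and strongly in $L^4_\loc$, with $Z\in X_c$. Since $\cH\ge0$, the field $Z_k$ satisfies $\cH(Z_k,Y)=0$ for all test fields $Y$. This equation passes to the limit. So $Z\in\cN_c$, and therefore $Z=0$. As $\mu_k\le\lambda_k\to0$, this contradicts Lemma \ref{Lem:Mass}.
\end{proof}

From now on $\lambda_k\to\infty$ and $\eps_k=\lambda_k^{-1/2}$. We use two classification theorems. In both, a local minimizer is a map that minimizes under compactly supported perturbations.
\begin{enumerate}[(L1)]
\item (Millot and Pisante \cite{MP}.) Let $u:\RR^3\to\RR^3$ be a nonconstant local minimizer of $\int\frac12|\nabla u|^2+\frac14(1-|u|^2)^2$ whose energy in $\BB_R$ is $O(R)$. Then $u=OU(\cdot-y_0)$ for some $O\in O(3)$ and $y_0\in\RR^3$.
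\item (Almgren and Lieb \cite[Theorem 2.2]{AL}, based on \cite{BCL}.) A nonconstant local minimizer $u:\RR^3\to\Sp^2$ of the Dirichlet energy has the form $O(y-y_0)/|y-y_0|$.
\end{enumerate}

\begin{lemma}\label{Lem:Mono}
There are $r_1,C>0$, independent of $k$ and $x$, such that $\|A_k\|_{H^2(\BB_{r_1}(x))}\le C$ in a suitable gauge. Moreover, $r^{-1}\cE_{\lambda_k}(c_k;\BB_r(x))+Cr$ is nondecreasing for $r\in(0,1]$.
\end{lemma}

\begin{proof}
In Uhlenbeck's gauge, the second equation in \eqref{Eq:EL} gives
\[
|\Delta A_k|\le C\big(|A_k||\nabla A_k|+|A_k|^3+|D\Phi_k|\big).
\]
This bounds $A_k$ locally in $W^{2,3/2}$, and then in $H^2$. In particular, the curvature is bounded in $L^6$ on unit balls, so $\int_{\BB_r(x)}|B|^2\le Cr^2$.

Let $e$ be the energy density. The tensor $e\,\delta_{ij}-D_i\Phi\cdot D_j\Phi-F_{il}\cdot F_{jl}$ is divergence free, and its trace is at least $e-|B|^2$. Hence $E(r)=\int_{\BB_r(x)}e$ satisfies $rE'\ge E-\int_{\BB_r(x)}|B|^2\ge E-Cr^2$.
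\end{proof}

\begin{lemma}\label{Lem:Blow}
Let $x_k\in\RR^3$ and $\rho_k\to0$. In gauges where $A_k$ is bounded in $H^2(\BB_{r_1}(x_k))$, put $u_k(y)=\Phi_k(x_k+\rho_ky)$ and $\ell_k=\lambda_k\rho_k^2$.
\begin{enumerate}[(i)]
\item If $\ell_k\to\ell<\infty$, then a subsequence converges in $C^1_\loc$. If $\ell=0$, the limit is constant. If $\ell>0$, it is a unit constant or has the form $OU(\sqrt\ell\,(y-y_0))$.
\item Let $\ell_k\to\infty$ and let $S\subset\RR^3$ be a closed discrete set. Assume that on each compact subset of $\RR^3\setminus S$ we have $|u_k|\ge\frac12$ and $|\nabla u_k|\le C$ for large $k$. Then a subsequence converges in $C^1_\loc(\RR^3\setminus S)$ to a map $u$ that is constant or of the form $O(y-y_0)/|y-y_0|$. Moreover, $\ell_k(1-|u_k|^2)\to|\nabla u|^2$ locally uniformly in $\RR^3\setminus S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rescaled potentials tend to zero in $C^0_\loc\cap W^{1,6}_\loc$. The map $u_k$ locally minimizes $\int\frac12|Du|^2+\frac{\ell_k}4(1-|u|^2)^2$. By Lemma \ref{Lem:Mono}, this energy is at most $CR$ in $\BB_R$ for large $k$.

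In case (i), elliptic estimates give convergence in $C^1_\loc$, and local minimality passes to the limit. For $\ell=0$ the limit is a bounded harmonic function. For $\ell>0$ we apply (L1).

In case (ii), the function $\nu_k=\ell_k(1-|u_k|^2)\in[0,\ell_k]$ solves
\[
-\frac1{2\ell_k}\Delta\nu_k+|u_k|^2\nu_k=|Du_k|^2.
\]
On a small ball away from $S$, the influence of the boundary values of $\nu_k$ is $O(\ell_ke^{-\kappa\sqrt{\ell_k}})$ in the interior, for some $\kappa>0$. By comparison, $\nu_k$ is locally bounded. Hence $|u_k|\to1$, and the equation $-D_iD_iu_k=\nu_ku_k$ gives local $C^{1,1/2}$ bounds. So $u_k\to u$ in $C^1_\loc(\RR^3\setminus S)$. The same comparison on smaller and smaller balls gives $\nu_k\to|\nabla u|^2$.

To see that $u$ is a local minimizer, choose a shell $\BB_{R+\delta}\setminus\BB_R$ whose closure avoids $S$. Let $v\in H^1(\BB_R,\Sp^2)$ agree with $u$ on $\Sp_R$. Extend $v$ across the shell by interpolating between $u$ and $u_k$, treating the modulus and the direction separately. In the shell, the energies of this extension and of $u_k$ have the same limit, because the convergence is $C^1$ and the potential terms are $O(\ell_k^{-1})$. Minimality of $u_k$ and lower semicontinuity give $\int_{\BB_R}|\nabla u|^2\le\int_{\BB_R}|\nabla v|^2$. We conclude by (L2).
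\end{proof}

\begin{lemma}\label{Lem:Struct}
After translations, gauge transformations and extraction of a subsequence, the following hold.
\begin{enumerate}[(i)]
\item The origin is the only zero of $\Phi_k$, the potentials $A_k$ are bounded in $H^2_\loc$, and $\Phi_k(\eps_k\,\cdot)\to OU$ in $C^1_\loc$ for some $O\in O(3)$.
\item We have $A_k\to A$ locally uniformly, $\Phi_k\to\Phi$ in $C^1_\loc(\RR^3\setminus\{0\})$, and $\mu_k\to|D\Phi|^2$ locally uniformly in $\RR^3\setminus\{0\}$. The limit $c=(A,\Phi)$ is equivalent to $c_\infty$ outside a finite set, and is centered at $0$.
\item The sequence $(c_k)$ is tight.
\item For each $\sigma>0$ there are $T,\delta>0$ such that, for large $k$, all $r\in[T\eps_k,\delta]$ and all $\phi\in H^1(\Sp_r,\RR^3)$,
\[
\sup_{\Sp_r}\mu_k\le\frac{2+\sigma}{r^2},\qquad
\int_{\Sp_r}\big[|D_{\tan}\phi|^2+2\lambda_k(\Phi_k\cdot\phi)^2\big]\ge\frac{2-\sigma}{r^2}\int_{\Sp_r}|\phi|^2.
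\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cZ_k=\{|\Phi_k|\le\frac12\}$ and $\delta_k(x)=\min\{1,\dist(x,\cZ_k)\}$.

\emph{Step 1: $\delta_k|D\Phi_k|\le C$.} Suppose that $\delta_k(z_k)|D\Phi_k(z_k)|\to\infty$. Let $x_k$ maximize $(\delta_k(z_k)-|x-z_k|)|D\Phi_k(x)|$, and put $\rho_k=|D\Phi_k(x_k)|^{-1}$. The rescaled maps satisfy $|u_k|\ge\frac12$ and $|Du_k|\le2$ on balls that exhaust $\RR^3$, and $|Du_k(0)|=1$. They converge to a nonconstant $C^1$ map on $\RR^3$ without zeros. This contradicts Lemma \ref{Lem:Blow}.

\emph{Step 2: cores.} Apply Lemma \ref{Lem:Blow}(i) with $\rho_k=\eps_k$ at arbitrary points $x_k\in\cZ_k$. The limit is always a vortex, which has a single nondegenerate zero. Consequently, for large $k$:
\begin{itemize}
\item every point of $\cZ_k$ lies within $C\eps_k$ of a zero of $\Phi_k$;
\item every zero has index $\pm1$, and the ball of radius $\eps_k$ around it has energy at least $\eps_k/C$;
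\item the zeros are finite in number, and their least mutual distance $d_k$ satisfies $d_k/\eps_k\to\infty$.
\end{itemize}

\emph{Step 3: $\liminf d_k>0$.} Otherwise, rescale by $\rho_k=d_k$ around a point of a closest pair. The rescaled zeros have mutual distances at least one, so they converge locally to a discrete set $S$ with at least two points. By Steps 1 and 2, Lemma \ref{Lem:Blow}(ii) applies. The limit has degree $\pm1$ around each point of $S$, which contradicts that lemma.

\emph{Step 4: the limit at unit scale.} By Steps 2 and 3 and Lemma \ref{Lem:Mono}, the zeros are the centers of disjoint balls of a fixed radius, each with energy at least a fixed positive constant. Their number is therefore bounded. As in Lemma \ref{Lem:Comp}, select a group of zeros at bounded mutual distance with nonzero total index, and move one of them to the origin. Choose gauges in which $A_k$ is bounded in $H^2_\loc$.

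Let $S$ be the finite set of limits of zeros. Step 1 and the comparison argument of Lemma \ref{Lem:Blow}(ii) give the convergences in (ii) away from $S$. There the limit $c$ has $|\Phi|=1$ and solves \eqref{Eq:EL} with $\mu=|D\Phi|^2$, so it is smooth in a suitable gauge. Each point of $S$ has degree $\pm1$, and the degrees have nonzero sum. Thus $c\in\cA_\infty$, and Proposition \ref{Prop:Inf} gives
\[
4\pi I_\infty\le\cE_\infty(c)\le\liminf\cE_{\lambda_k}(c_k)\le\limsup\cE_{\lambda_k}(c_k)\le4\pi I_\infty.
\]
Hence $c$ is equivalent to $c_\infty$, $S=\{0\}$, and $\lim_R\limsup_k\cE_{\lambda_k}(c_k;\RR^3\setminus\BB_R)=0$. The last property excludes zeros escaping to infinity. This proves (i) and (ii).

If $|x_k|\to\infty$, the same compactness argument around $x_k$ gives a limit with $D\Phi=0$, so $\mu_k(x_k)\to0$. This proves (iii).

\emph{Step 5: intermediate scales.} If (iv) fails, then along a subsequence it fails at radii $r_k\to0$ with $r_k/\eps_k\to\infty$. By Lemma \ref{Lem:Blow}(ii) with $S=\{0\}$, we have $\Phi_k(r_k\,\cdot)\to O'\omega$ and $r_k^2\mu_k(r_k\,\cdot)\to2$ uniformly on $\Sp^2$, for some $O'\in O(3)$. So it is the second inequality that fails. Normalize the offending fields in $L^2(\Sp^2)$. Since $r_kA_k(r_k\,\cdot)\to0$ and $\lambda_kr_k^2\to\infty$, they converge in $L^2$ to a field $v$ with
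\[
v\cdot O'\omega=0,\qquad\int_{\Sp^2}|v|^2=1,\qquad\int_{\Sp^2}|\nabla v|^2\le2-\sigma.
\]
But \eqref{Eq:Ang} with $\eta=0$ shows that $\int|\nabla v|^2\ge2\int|v|^2$ for such fields.
\end{proof}

\begin{proposition}\label{Prop:Large}
If $\lambda_k\to\infty$, then $\dim\cN_{c_k}\le4$ for large $k$.
\end{proposition}

\begin{proof}
Suppose that $\dim\cN_{c_k}\ge5$, and normalize the sequence as in Lemma \ref{Lem:Struct}. By Lemma \ref{Lem:NInf}, $\dim\cN_c\le1$. Fix a compact set $P\subset\RR^3\setminus\{0\}$ such that restriction to $L^2(P)$ is injective on $\cN_c$. We can choose $Z_k=(a_k,\phi_k)\in\cN_{c_k}$ with $\|Z_k\|_{c_k}=1$ that satisfies the following conditions, of which there are at most four:
\[
\int_PZ_k\cdot Y=0\quad(Y\in\cN_c),\qquad\int_{\BB_1}\hat\phi_k\cdot O\partial_iU=0\quad(i=1,2,3).
\]
Here $\hat\phi_k(y)=\eps_k^{1/2}\phi_k(\eps_ky)$. Recall that $\cH(Z_k,Y)=0$ for every $Y\in X_{c_k}$.

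\emph{The core.} The fields $\hat\phi_k$ are bounded in $L^6$. Their covariant derivatives and the functions $\Phi_k(\eps_k\,\cdot)\cdot\hat\phi_k$ are bounded in $L^2$. Let $\hat\phi$ be a weak limit. Test the equation with $Y=(0,\eps_k^{-1/2}\psi(\cdot/\eps_k))$, where $\psi\in C_c^\infty(\BB_R)$. The term containing $\Phi_k\times Y$ tends to zero because $\|Y\|_{L^2}\to0$. The term containing $a_k$ is at most $C\|D\Phi_k\|_{L^{3/2}(\BB_{R\eps_k})}$, which also tends to zero. So $O^{-1}\hat\phi$ satisfies the hypotheses of Lemma \ref{Lem:NCore}, and the orthogonality conditions give $\hat\phi=0$. For every $T$, we conclude that
\begin{equation}\label{Eq:Core}
\int_{\BB_{T\eps_k}}\mu_k|\phi_k|^2\le\int_{\BB_T}|\hat\phi_k|^2\to0.
\end{equation}

\emph{The unit scale.} We may assume that $Z_k\to Z=(a,\phi)$ weakly in $H^1_\loc$ and strongly in $L^4_\loc$. Since $\lambda_k\int(\Phi_k\cdot\phi_k)^2\le1$, we have $\Phi\cdot\phi=0$, and so $Z\in X_c$. Let $Y=(a',\psi)$ be Lipschitz, compactly supported away from $0$, and such that $\Phi\cdot\psi=0$. The fields
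\[
Y_k=\big(a',\ \psi-(\psi\cdot n_k)n_k\big)
\]
converge to $Y$ in $H^1$, and the term $2\lambda_k(\Phi_k\cdot\phi_k)(\Phi_k\cdot\,)$ in $\cH(Z_k,Y_k)$ vanishes identically. By Lemma \ref{Lem:Struct}(ii), the equation $\cH(Z_k,Y_k)=0$ passes to the limit. Thus $Z\in\cN_c$, and therefore $Z=0$. For all $0<\delta<R$, we get
\begin{equation}\label{Eq:Outer}
\int_{\BB_R\setminus\BB_\delta}\mu_k|\phi_k|^2\to0.
\end{equation}

\emph{The intermediate scales.} Take $T,\delta$ from Lemma \ref{Lem:Struct}(iv) with $\sigma=\frac1{20}$, and put $\Omega_k=\BB_\delta\setminus\BB_{T\eps_k}$. Hardy's inequality gives $\int_{\RR^3}|D_\omega\phi_k|^2\ge\frac14\int_{\RR^3}r^{-2}|\phi_k|^2$. Adding the estimate on spheres, we obtain
\[
1=\|Z_k\|_{c_k}^2\ge\Big(\frac14+2-\sigma\Big)\int_{\Omega_k}\frac{|\phi_k|^2}{r^2}.
\]
It follows that
\begin{equation}\label{Eq:Neck}
\int_{\Omega_k}\mu_k|\phi_k|^2\le\frac{2+\sigma}{9/4-\sigma}=\frac{41}{44}.
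\end{equation}
By \eqref{Eq:Core}, \eqref{Eq:Outer} and \eqref{Eq:Neck}, $\limsup_k\int_{\BB_R}\mu_k|\phi_k|^2\le\frac{41}{44}$ for every $R$. Since $(c_k)$ is tight and $Z_k\to0$ in $L^4_\loc$, this contradicts Lemma \ref{Lem:Mass}.
\end{proof}

\appendix
\section{Some properties of the radial profiles}

We prove the two statements about one-dimensional minimizers that were used above.

\begin{lemma}\label{Lem:Profile}
For $\lambda>0$, the functional $I_\lambda$ has exactly one nonnegative minimizer. It satisfies $0<K,h<1$ on $(0,\infty)$, $K(0)=h(\infty)=1$ and $K(\infty)=0$, and $c_\lambda\in\cA_\lambda$ has charge one.
\end{lemma}

\begin{proof}
The direct method gives a minimizer, and truncation shows that $K,h\le1$. Finiteness of $I_\lambda$ forces the stated limits and shows that the fields \eqref{Eq:Ansatz} are in $H^1_\loc$. Their charge is $\int_0^\infty((1-K^2)h)'\,dr=1$. The strict inequalities follow from the strong maximum principle applied to
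\begin{equation}\label{Eq:ODE}
K''=K(h^2-b),\qquad(r^2h')'=h\big(2K^2-\lambda r^2(1-h^2)\big).
\end{equation}

Write $I_\lambda=E_1+E_2+E_3$, where $E_1$ consists of the first two terms, $E_2$ of the next two, and $E_3$ is the potential term. Minimality under dilations gives $E_1=E_2+3E_3$. Multiplying the equation for $h$ by $h$ gives $2E_2=\lambda\int r^2h^2(1-h^2)$. Here the error from a cut-off between $R$ and $2R$ is at most $C\int_R^{2R}(1-h^2)\,dr$, which tends to zero. Hence every minimizer satisfies
\begin{equation}\label{Eq:Virial}
\min I_\lambda=2E_2+4E_3=\lambda\int_0^\infty r^2(1-h^2)\,dr.
\end{equation}
Let $(K_1,h_1)$ and $(K_2,h_2)$ be minimizers. The pairs $(K_1\vee K_2,h_1\wedge h_2)$ and $(K_1\wedge K_2,h_1\vee h_2)$ have total energy at most $2\min I_\lambda$, so both are minimizers. By \eqref{Eq:Virial}, $h_1\wedge h_2=h_1\vee h_2$. Then $K_1=K_2$ by \eqref{Eq:ODE}.
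\end{proof}

\begin{lemma}\label{Lem:G}
A nonnegative minimizer $K_\infty$ of $I_\lambda(\cdot,1)$ exists, satisfies $0<K_\infty<1$, and has the properties \eqref{Eq:G}.
\end{lemma}

\begin{proof}
We drop the subscript. As before, a minimizer exists, with $0<K<1$, $K(0)=1$, $K(\infty)=0$ and $K''=K(1-b)$. The function $w=r(1-K^2)+r^2KK'$ satisfies
\[
w'=(1-K^2)^2+r^2(K')^2+r^2K^2>0,
\]
and $w\to0$ along a sequence $r\to0$, because $K'\in L^2$. So $w>0$, and $b'=-2w/r^4<0$. Hence $K$ is first concave and then convex, which with its limits gives $K'<0$. That is, $G>0$.

The equation for $K$ reads $G'=G^2-1+b$, so $G''=2GG'+b'$. If $G'(r_0)\le0$ for some $r_0$, then $G'$ is negative and decreasing on $(r_0,\infty)$. This is incompatible with $G>0$. Thus $G'>0$. If $G$ reached the value $1$, it would blow up at a finite radius, so $G<1$. Since $b\to0$, the equation for $G$ shows that $G(\infty)=1$.
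\end{proof}

\end{document}
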